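# Smooth rational projective varieties without cylinders

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge 3$ we construct a smooth rational complex projective variety of dimension $n$ with no open subset of the form $Z\times\mathbb A^1$. This answers a question of Cheltsov, Dubouloz and Park. No affine cone over such a variety admits a nontrivial action of the additive group. We also construct a smooth prime Fano threefold of genus $7$ over $\mathbb C(t)$ which is rational over that field and contains no cylinder defined over it.

## 1. Introduction

We work over $\mathbb C$ unless another field is named. A *cylinder* in a variety is a nonempty Zariski open subset isomorphic to $Z\times\mathbb A^1$.

Kishimoto, Prokhorov and Zaidenberg showed that cylinders govern $\mathbb G_a$-actions on affine cones [KPZ1]. In [KPZ2] they asked whether every rational Fano threefold contains a cylinder, singling out the prime Fano threefolds of genus $7$, $9$ and $10$. The general form of the problem is the following.

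**Question** ([CDP, §1], [CPPZ, Question 1.4]). Does every smooth rational projective variety contain a cylinder?

The best previous results are these.

- The answer is yes for surfaces. For smooth projective surfaces over any field of characteristic zero, containing a cylinder is a birational invariant [Saw].
- There are *singular* rational surfaces without cylinders. Smooth del Pezzo surfaces of degree at most $3$ have no anticanonically polar cylinders, but they do have other cylinders. See [CPPZ, §2].
- All prime Fano threefolds of genus $12$ contain cylinders, as do codimension one families in genus $9$ and $10$; see [KPZ2]. Virin [Vir] recently proved that all prime Fano threefolds of genus $9$ and $10$ do. Genus $7$ is conjectured to behave differently [CPPZ].

We answer the Question negatively in every dimension in which it was open.

**Theorem A.** *For every $n\ge3$ there is a smooth rational projective variety of dimension $n$ that contains no cylinder.*

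By [KPZ1], no affine cone over such a variety, for any polarization, admits a nontrivial $\mathbb G_a$-action. It also follows that containing a cylinder is not a birational invariant of smooth projective varieties of dimension at least $3$.

In dimension three we prove more. Let $W\subset\mathbb P^3\times\mathbb P^2$ be a general complete intersection of divisors of bidegrees $(1,1)$ and $(2,1)$. This Fano threefold is the blowup of $\mathbb P^3$ along a smooth curve of degree $7$ and genus $5$, and it is a conic bundle over $\mathbb P^2$.

**Theorem B.** *There is a smooth projective threefold $X$ with a conic bundle $X\to\mathbb P^2$ such that:*

1. *Zariski locally over $\mathbb P^2$, the threefold $X$ is isomorphic to $W$;*
2. *the blowup of $X$ along a suitable smooth curve contains a cylinder;*
3. *$X$ contains no cylinder.*

By (1) and [BHSV], every point of $X$ has a neighbourhood isomorphic to an open subset of $\mathbb A^3$. So even uniform rationality does not imply the existence of a cylinder.

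The examples of dimension $n\ge4$ rest on the following result.

**Theorem C.** *There is a smooth prime Fano threefold of genus $7$ over $K=\mathbb C(t)$ that is $K$-rational and contains no cylinder defined over $K$.*

Our complex examples are not Fano. Whether complex prime Fano threefolds of genus $7$ contain cylinders is not decided here.

**Method.** The threefold $X$ is an elementary transform of $W$ along a very general curve. Invariants of binary forms turn a cylinder in $X$ into an inequality for a valuation on $\mathbb P^2$ (§4). This combines the log Noether–Fano method (see [CDP]) with Sarkisov's formula for the discriminant of a conic bundle. The inequality leaves only valuations close to the order of vanishing at a point of the discriminant (§5), and these are excluded in §6.

Sections 7 and 8 are independent of §§3–6. They use the multiplier ideal argument of Zhuang and Kollár [Zh, Ko], and Makar-Limanov's idea of degenerating a locally nilpotent derivation.

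## 2. The valuation at infinity

We write $A_X(v)$ for the log discrepancy of a divisorial valuation $v$ on a smooth variety $X$, extended by $A_X(cv)=cA_X(v)$.

Let $X$ be smooth and projective over a field $K$ of characteristic zero, and suppose $Z\times\mathbb A^1\subset X$ is a cylinder. Let $v$ be the order of vanishing along $E=Z\times\{\infty\}$. Let $C$ be the generic fibre of $Z\times\mathbb P^1\to Z$; it maps to $X$. A nonconstant $h\in K(Z)$ defines a pencil $\mathcal M_h$ on $X$ without fixed components.

**Lemma 2.1.** *We have $-K_X\cdot C=A_X(v)+1$. Every effective divisor $D$ on $X$ satisfies $D\cdot C\ge v(D)$, with equality if $D\in\mathcal M_h$.*

*Proof.* After shrinking $Z$ we have a morphism $\iota\colon Z\times\mathbb P^1\to X$ that is an open embedding outside $E$. Hence $K_{Z\times\mathbb P^1}=\iota^*K_X+(A_X(v)-1)E$. Intersecting with $C$ gives the first claim. The divisor $\iota^*D-v(D)E$ is effective, and it does not dominate $Z$ if $D\in\mathcal M_h$. ∎

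## 3. Construction of the threefold

### 3.1. Elementary transforms

The threefold $W$ is the bundle of isotropic lines of a quadratic form $q\colon\mathcal V\to\mathcal O(1)$, where $\mathcal V=\ker(\mathcal O^4\to\mathcal O(1))$ on $\mathbb P^2$. Its discriminant $\Delta$ is a quintic, smooth by Bertini's theorem.

By the Lefschetz theorem, $\operatorname{Pic}W$ is generated by the two hyperplane classes. Therefore:

- every divisor has even degree on the fibres, so the generic conic has no rational point;
- the preimage of every irreducible plane curve is irreducible.

Fix
$$N=1500,$$
and a smooth plane curve $B=\{f=0\}$ of degree $2N$ transverse to $\Delta$. Its preimage $W_B$ is a smooth surface. A section $\lambda$ of $W_B\to B$ avoids the nodes of the fibres. It therefore corresponds to an isotropic line subbundle $\Lambda\subset\mathcal V|_B$ that is nowhere in the kernel of the bilinear form $b$, where $q(x)=b(x,x)$.

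We apply Kneser's neighbour construction. Put
$$\mathcal V'=\{u\in\mathcal V: b(u|_B,\Lambda)=0\}.$$
Near a point of $B$, lift a generator of $\Lambda$ to a section $x$ of $\mathcal V$. Changing $x$ by a multiple of $f$, we may assume that $q(x)$ is a local equation of $B$. Choose $u$ with $b(x,u)=1$ and put $\tilde x=x-\frac12q(x)u$. Then $q(\tilde x)\in(f^2)$.

The reflection $\tau_x(y)=y-2b(x,y)x/q(x)$ preserves $\mathcal V'$ and sends $u$ to $-2\tilde x/q(x)$. Hence
$$\tau_x\mathcal V=\mathcal V'+\mathcal O\cdot\tilde x/f .$$
Two lifts of a generator of $\Lambda$ with $q\in(f^2)$ differ by an element of $f\mathcal V'$. So the right side is independent of all choices.

These lattices glue with $\mathcal V|_{\mathbb P^2\setminus B}$ to a quadratic bundle $\mathcal V_\lambda$ that is Zariski locally isometric to $\mathcal V$. Let
$$\pi\colon X_\lambda\to\mathbb P^2$$
be its conic bundle. It is smooth and projective, coincides with $W$ over $\mathbb P^2\setminus B$, and satisfies Theorem B(1).

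Over the completed local ring at the generic point of $B$, choose a standard basis $e_+,e_0,e_-$ of the split form, with $e_+$ isotropic and lifting $\Lambda$. Then $\mathcal V_\lambda=\langle e_+/f,\,e_0,\,fe_-\rangle$. Thus $W$ and $X_\lambda$ have fibre coordinates $z$ and $z'$ with
$$\lambda=\{z=f=0\},\qquad z'=z/f. \tag{3.1}$$

Let $\widetilde X$ be the blowup of $X_\lambda$ along the section over $B$ given by $1/z'=f=0$. By (3.1), the map $W\dashrightarrow\widetilde X$ contracts no divisor, so it is an open embedding outside codimension two. Removing a subset of codimension two does not destroy the existence of a cylinder, since one can shrink $Z$. As $W$ is a blowup of $\mathbb P^3$, this proves Theorem B(2).

### 3.2. Invariant divisors

Let $X$ be $W$ or $X_\lambda$. Put $\xi=-K_{X/\mathbb P^2}$ and $L=\pi^*\mathcal O(1)$. Then
$$\operatorname{Pic}X=\mathbb Z\xi\oplus\mathbb ZL,\qquad \xi L^2=2,\qquad \xi^2L=-5 .$$

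Let $0\ne\varphi\in H^0(X,k\xi+jL)$ with $k\ge1$. In a fibre coordinate, $\varphi=P(z)\partial_z^k$, where $P$ is a binary form of degree $2k$.

By an *invariant* we mean a homogeneous $\mathrm{PGL}_2$-invariant polynomial $I$ of degree $r\ge1$ on $H^0(\mathbb P^1,T_{\mathbb P^1}^{\otimes k})$. By descent, $I(\varphi)$ is a section of $\mathcal O(rj)$ over $\mathbb P^2\setminus\Delta$. It is also regular along $\Delta$. Indeed, étale locally at the generic point of $\Delta$, contract one component of the fibre. This gives a $\mathbb P^1$-bundle on which $\varphi$ is regular outside codimension two, and hence everywhere.

If $I(\varphi)\neq0$, we call
$$\Theta=\frac1{rk}\operatorname{div}I(\varphi)$$
an *invariant divisor* of $\varphi$. It is an effective $\mathbb Q$-divisor of degree $j/k$ on $\mathbb P^2$.

**Lemma 3.1.**

(a) *On the geometric generic fibre, $\varphi$ has no zero of multiplicity greater than $k$. Consequently $\varphi$ has an invariant divisor.*

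(b) *If the divisors $D_1,D_2$ of $\varphi_1,\varphi_2\in H^0(X,k\xi+jL)$ have no common component, then*
$$\operatorname{div}\operatorname{Res}(\varphi_1,\varphi_2)=\pi_*(D_1\cdot D_2)+k^2\Delta .$$

*Proof.* (a) Such a zero would be unique, so it would be a rational point of the generic conic. By Hilbert's theorem, all invariants vanish on a binary form of degree $2k$ only if it has a root of multiplicity greater than $k$.

(b) The two sides agree outside the irreducible curve $\Delta$, because there the order of the resultant is the intersection number. The left side has degree $4kj$, while $\pi_*(D_1\cdot D_2)$ has degree $(k\xi+jL)^2L=4kj-5k^2$. ∎

### 3.3. Choosing the section

For a plane curve $G$, let $\deg(\Theta\smallsetminus G)$ be the degree of the divisor obtained from $\Theta$ by deleting the components contained in $G$.

**Proposition 3.2.** *There is a section $\lambda$ such that $X=X_\lambda$ has the following property.*

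> **(T)** *For all $k\ge1$ and $j$, every nonzero $\varphi\in H^0(X,k\xi+jL)$, and every plane curve $G$ of degree at most $N$ (possibly empty), some invariant divisor $\Theta$ of $\varphi$ satisfies $\deg(\Theta\smallsetminus G)>N$.*

*Proof.* Choose a section $\lambda_0$, which exists by Tsen's theorem. Choose distinct points $p_1,\dots,p_M\in B\setminus\Delta$ with $M>6N^2$, and put
$$\lambda_*=\lambda_0+\sum_i\pi^{-1}(p_i)\subset W_B .$$
For $M$ large, $|\lambda_*|$ is big and base point free. Its general member is then irreducible, and hence a section. We show that a very general member works.

Fix $k$ and $j$. Consider triples $(\lambda,[\psi],[g])$, where $\lambda\in|\lambda_*|$, $0\neq\psi\in H^0(W,k\xi+(j+2Nk)L)$, and $g$ is a nonzero form of degree $N$. Let $\mathcal Z$ be the set of triples satisfying:

(i) $\psi$ has multiplicity at least $2k$ on $W$ at every point of $\operatorname{Supp}\lambda$;

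(ii) for every invariant $I$, of degree $r$, we have $I(\psi)=f^{rk}h_1h_2$, where $h_1$ divides a power of $g$, and $h_2$ is zero or has degree at most $Nrk$.

Condition (i) is closed, because the universal divisor is flat, hence open, over $|\lambda_*|$. Condition (ii) is closed, because the possible factors vary in finitely many projective spaces for each $I$. So $\mathcal Z$ has closed image in $|\lambda_*|$.

Suppose (T) fails on $X_\lambda$ for some $\varphi$ with these $k,j$ and some $G$. Enlarge $G$ to a curve $\{g=0\}$ of degree $N$. By (3.1),
$$f^kP(z')\partial_{z'}^k=f^{2k}P(z/f)\partial_z^k .$$
So $\psi=f^k\varphi$ is regular on $W$ and has multiplicity at least $2k$ along $\lambda$. Thus $(\lambda,[\psi],[g])\in\mathcal Z$. There are countably many pairs $(k,j)$, so it suffices to show that $\lambda_*$ is not in the image of $\mathcal Z$.

Suppose $(\lambda_*,[\psi],[g])\in\mathcal Z$. By Lemma 3.1(a), choose $I$ with $I(\psi)\ne0$. By (i), the coefficients of $\psi$ in an étale local trivialization vanish to order at least $2k$ at each $p_i$. Hence $I(\psi)$ vanishes there to order at least $2rk$. Since $B$ is smooth, $h_1h_2$ vanishes at each $p_i$ to order at least $rk$.

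The curve $\{g=0\}$ contains at most $2N^2$ of the $p_i$. So the divisor $\frac1{rk}\operatorname{div}h_2$, of degree at most $N$, has multiplicity at least $1$ at $M-2N^2$ or more points of $B$. Write it as $aB+\Theta'$ with $B\not\subset\operatorname{Supp}\Theta'$. Then $a\le\frac12$, and
$$\tfrac12(M-2N^2)\le\Theta'\cdot B\le2N^2 .$$
This contradicts $M>6N^2$. ∎

In §§4–6, $X=X_\lambda$ satisfies (T). We assume that $X$ contains a cylinder $Z\times\mathbb A^1$ and derive a contradiction.

## 4. An inequality on the plane

The field $\mathbb C(Z)$ is not contained in $\mathbb C(\mathbb P^2)$. Otherwise the two would be equal, since $\mathbb C(Z)$ is algebraically closed in $\mathbb C(X)$, and the generic conic would be rational.

Choose $h\in\mathbb C(Z)\setminus\mathbb C(\mathbb P^2)$. Then $\mathcal M=\mathcal M_h\subset|k\xi+jL|$ with $k\ge1$. With $v$ and $C$ as in §2, put
$$\sigma=j/k,\qquad d=L\cdot C\ge0,\qquad w=v|_{\mathbb C(\mathbb P^2)} .$$
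Since $-K_X=\xi+3L$, Lemma 2.1 gives
$$v(D)/k=A_X(v)+1+(\sigma-3)d\qquad(D\in\mathcal M). \tag{4.1}$$

By (T) we have $\sigma>N$, so $v(D)>0$ for all $D\in\mathcal M$. If $w$ were trivial, $v$ would be given by a prime divisor on $X$, and this would be a fixed component of $\mathcal M$. So $w$ is nontrivial.

Comparing transcendence degrees of residue fields shows that $w$ is divisorial, and that the residue field of $v$ is transcendental over that of $w$. Put $A=A_{\mathbb P^2}(w)$. For an effective $\mathbb Q$-divisor $\Theta$ on $\mathbb P^2$, put
$$\nu(\Theta)=d\deg\Theta-w(\Theta).$$
The function $\nu$ is additive. It is nonnegative, by Lemma 2.1 applied to $\pi^*\Theta$.

**Proposition 4.1.** *Let $\Theta$ be either an invariant divisor of a member of $\mathcal M$, or the divisor*
$$\tfrac14\Delta+\Psi,\qquad \Psi=\frac1{4k^2}\pi_*(D_1\cdot D_2),$$
*where $D_1\ne D_2$ belong to $\mathcal M$. Then*
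$$\nu(\Theta)<3d-A. \tag{4.2}$$

*Proof.* For a divisorial valuation $u=c\cdot\operatorname{ord}_E$ and a rational $k$-canonical form $\Omega$, put $a(u,\Omega)=c(\operatorname{ord}_E\Omega+k)$. By the Hurwitz formula, this number is unchanged when $u$ and $\Omega$ are extended to a finite extension of the function field.

Let $D=\operatorname{div}\varphi\in\mathcal M$. Near the centre of $w$, trivialize $\mathcal O(1)$ and choose a generator $\omega$ of $K_{\mathbb P^2}$. The form $\Omega=\omega^k/\varphi$ has divisor $-D$ near the centre of $v$. So
$$a(v,\Omega)=kA_X(v)-v(D).$$

Over an algebraically closed valued field, a residually transcendental valuation on the function field of $\mathbb P^1$ is the Gauss valuation in a suitable coordinate. After a finite extension of $\mathbb C(\mathbb P^2)$, we may therefore choose a fibre coordinate $z$ with
$$v\Big(\sum a_iz^i\Big)=\min_i w(a_i).$$
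The divisor of $v$ is now the product of the divisor of $w$ with $\mathbb P^1$. Hence $a(v,(\omega\wedge dz)^k)=kA$. Writing $\varphi=P(z)\partial_z^k$, we get $a(v,\Omega)=kA-v(P)$.

Comparing the two expressions and using (4.1) gives
$$v(P)/k=A+1+(\sigma-3)d .$$
An invariant of degree $r$ has $w$-value at least $r\,v(P)$. The same holds for the resultant, which has total degree $4k$. By Lemma 3.1(b), in both cases we obtain
$$w(\Theta)\ge A+1+(\sigma-3)d .$$
Since $\deg\Theta=\sigma$, this proves (4.2). ∎

Inequality (4.2) is unchanged if $w$, $d$ and $A$ are multiplied by the same positive number. We rescale freely from now on.

Two consequences will be used. First,
$$0\le\nu(\Psi)<\tfrac74d-A+\tfrac14w(\Delta). \tag{4.3}$$
Second, suppose $c>0$, $\deg G\le N$, and $\nu(\Gamma)\ge c\deg\Gamma$ for every irreducible curve $\Gamma\not\subset G$. Then (T) and (4.2) give
$$cN<3d-A. \tag{4.4}$$

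## 5. Locating the valuation

**Lemma 5.1.** *Let $w$ be a divisorial valuation centred at $p\in\mathbb P^2$, with $w(\mathfrak m_p)=1$ and log discrepancy $A$. Let $s\ge1$ be the maximum of $w(\ell)$ over all lines $\ell$. There is a number $\alpha\ge s$ such that:*

(a) *$w(G)\le\alpha\operatorname{mult}_pG$ for every curve $G$;*

(b) *$w(G)\,w(G')\le\alpha\deg G\deg G'$ if $G$ and $G'$ have no common component;*

(c) *$A\ge1+\alpha$;*

(d) *$\alpha-s\le(s-1)(A-1-s)$.*

*Proof.* Let $\alpha=\alpha(w)$ be the skewness of $w$ in the valuative tree. We use the following formulas from [FJ, Chapters 3 and 6]. For branches $\beta,\beta'$ at $p$, with multiplicities $m,m'$ and curve valuations $w_\beta,w_{\beta'}$,
$$w(\beta)=m\,\alpha(w\wedge w_\beta),\qquad \beta\cdot\beta'=mm'\,\alpha(w_\beta\wedge w_{\beta'}).$$
Moreover,
$$A=2+\int_1^\alpha m(t)\,dt,$$
where $m(t)$ is the least multiplicity of a branch with $\alpha(w\wedge w_\beta)\ge t$.

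Statements (a) and (c) follow at once. In a tree,
$$\alpha(w_\beta\wedge w_{\beta'})\ge\min\{\alpha(w\wedge w_\beta),\ \alpha(w\wedge w_{\beta'})\}.$$
So $w(\beta)w(\beta')\le\alpha\,(\beta\cdot\beta')$, and Bézout's theorem gives (b).

If $s=1$, then $w=\operatorname{ord}_p$ and (d) is trivial. Let $s=w(\ell)>1$. A branch $\beta$ with $\alpha(w\wedge w_\beta)>s$ satisfies $\beta\cdot\ell=sm$. Hence $m(s-1)$ is a positive integer. So $m(t)\ge1/(s-1)$ for $t>s$, which gives (d). ∎

**Proposition 5.2.** *There are a point $p\in\Delta$ and a line $\ell\ni p$ such that, for all $\Theta$ and $\Psi$ as in Proposition 4.1,*
$$\deg\Theta-\operatorname{mult}_p\Theta<\tfrac{11}{10},\qquad \deg(\Psi\smallsetminus\ell)<14 .$$

*Proof.* Suppose first that the centre of $w$ is a curve $G$, and scale so that $w=\operatorname{ord}_G$. Then $A=1$, and $d>\frac13$ by (4.2). Every irreducible $\Gamma\ne G$ has $\nu(\Gamma)=d\deg\Gamma$. If $\deg G\ge4$, then also $\nu(G)=d\deg G-1\ge\frac d4\deg G$. So (4.4) applies with $c=d/4$, using the curve $G$ if $\deg G\le3$ and the empty curve otherwise. It gives $N<12$, which is false.

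Thus the centre is a point $p$. Scale so that $w(\mathfrak m_p)=1$, and take $\alpha$ and $s=w(\ell)$ from Lemma 5.1. Put $u=w(\Delta)$. Since $\Delta$ is smooth, $u\le\alpha$. By (4.3) and Lemma 5.1(c),
$$d>\tfrac47\left(1+\alpha-\tfrac u4\right). \tag{5.1}$$

**Case 1: $u\ge5$.** Choose a conic $Q$, possibly singular, meeting $\Delta$ at $p$ with multiplicity at least $5$. Its equation lies in $\mathcal I_\Delta+\mathfrak m_p^5$, so $w(Q)\ge5$. By (5.1), $d>\frac37\alpha$. For irreducible $\Gamma\not\subset Q$, Lemma 5.1(b) gives
$$w(\Gamma)/\deg\Gamma\le\tfrac25\alpha<\tfrac{14}{15}d .$$
Now (4.4) with $c=d/15$ gives $N<45$, which is false.

**Case 2: $u<5$ and $s\ge2$.** Here $1-\frac u4\ge-\frac u{20}\ge-\frac\alpha{20}$, so $d>\frac{19}{35}\alpha$ by (5.1). For irreducible $\Gamma\ne\ell$,
$$w(\Gamma)/\deg\Gamma\le\tfrac12\alpha<\tfrac{35}{38}d .$$
Now (4.4) with $c=3d/38$ gives $N<38$, which is false.

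**Case 3: $s<2$.** This is the only remaining case. If $p\in\Delta$, the equation of $\Delta$ is a nonzero linear form modulo $\mathfrak m_p^2$. Hence $u\le s$.

Put $x=d-1$ and $\gamma=A-1-s\ge0$. Since $\nu(\ell)\ge0$, we have $s-1\le x$. Inequality (4.3) gives
$$0\le\nu(\Psi)<\tfrac74x-\gamma. \tag{5.2}$$
In particular $x>0$ and $\gamma<\frac74x$. By Lemma 5.1(b) and (d), every irreducible $\Gamma\ne\ell$ satisfies
$$\frac{w(\Gamma)}{\deg\Gamma}\le\frac\alpha s\le1+\frac{s-1}{s}\,\gamma\le1+\tfrac74x\min\{\tfrac12,x\}. \tag{5.3}$$
So $\nu(\Gamma)\ge\frac x8\deg\Gamma$. Together with (5.2), this gives $\deg(\Psi\smallsetminus\ell)<14$.

Since $3d-A\le1+3x$, inequality (4.4) gives $Nx/8<1+3x$. Hence $x<1/184$. By (5.3),
$$d-\alpha/s\ge x-\tfrac74x^2\ge0.99\,x .$$

It follows that $0.99\,(1-y/\alpha)\le d-y$ for all $y\in[0,\alpha/s]$, since this linear inequality holds at both endpoints. Take $y=w(\Gamma)/\deg\Gamma$ and use Lemma 5.1(a). We obtain
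$$0.99\,(\deg\Gamma-\operatorname{mult}_p\Gamma)\le\nu(\Gamma).$$
This also holds for $\Gamma=\ell$, where the left side is zero. By additivity and (4.2),
$$\deg\Theta-\operatorname{mult}_p\Theta<\frac{1+3x}{0.99}<\frac{11}{10}.$$
Finally, apply this to $\Theta=\frac14\Delta+\Psi$. Since $\frac54>\frac{11}{10}$, we must have $p\in\Delta$. ∎

## 6. The pencil of lines through $p$

We now construct a section of some $\xi+j'L$ that violates (T).

Let $S'\to\mathbb P^2$ be the blowup of $p$, with exceptional curve $e$. Let $T$ be the set of lines through $p$, other than $\ell$, that meet $\Delta$ in five distinct points. Projection from $p$ has degree $4$ on the genus $6$ curve $\Delta$, so it has at most $18$ branch points. Counting also $\ell$ and the tangent line at $p$, the set $T$ omits at most $20$ lines of the pencil. Let $S'_T\subset S'$ be the preimage of $T$.

A *model* is a projective conic bundle $Y\to S'_T$ that agrees with $X$ away from $e$ and has smooth fibres over $e$. Write $E_Y$ for the preimage of $e$.

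Models exist. The pullback of $X$ to $S'_T$ is a smooth family of surfaces over $T$. One component of $\pi^{-1}(p)$ gives a family of $(-1)$-curves in it, which we contract. Further models arise by elementary transformations along sections of $E_Y\to T$.

For any model, each fibre $F$ of $Y\to T$ is a smooth projective surface. It carries a conic bundle over $\mathbb P^1$ with exactly four singular fibres. Denote the fibre class of this conic bundle by $\mathsf f$, and put $\xi_Y=-K_{Y/S'_T}$.

### 6.1. A good model

**Lemma 6.1.** *Let $\kappa$ be a field of characteristic zero, and let $P$ be a binary form of degree $2k$ over $\kappa[[t]]$, not divisible by $t$. Suppose that:*

- *$P$ has no root of multiplicity greater than $k$ over $\overline{\kappa((t))}$;*
- *the divisor of $P$ on $\mathbb P^1_{\kappa[[t]]}$ has multiplicity at most $k$ at every $\kappa$-point of the closed fibre.*

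*Then some invariant $I$, of degree $r$, satisfies $\operatorname{ord}_tI(P\partial_z^k)\le rk/2$.*

*Proof.* If $P\bmod t$ has no root of multiplicity greater than $k$, then some invariant is a unit. Otherwise that root is $\kappa$-rational, and we place it at $z=0$.

Any two discs in $\overline{\kappa((t))}$ that contain more than $k$ roots of $P$ meet, so they are nested. Hence there is a smallest closed disc $\{\operatorname{ord}(z-z_0)\ge\rho\}$ with this property, and $0<\rho<\infty$. It is Galois invariant. We may take $z_0\in t\kappa[[t]]$ to be the mean of the roots in it, and then translate $z_0$ to $0$.

Write $P=\sum a_iz^i$, and put
$$\eta(y)=\min_i\{\operatorname{ord}a_i+(i-k)y\}.$$
The substitution $z=t^\rho z'$ gives $P\partial_z^k=t^{\eta(\rho)}P'\partial_{z'}^k$, with $P'$ primitive. By the choice of the disc, the reduction of $P'$ has no root of multiplicity greater than $k$, including at infinity. So some invariant has order exactly $r\eta(\rho)$.

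The function $\eta$ is concave, with slopes in $[-k,k]$, and $\eta(0)=0$. The multiplicity hypothesis says that $\eta(1)\le0$. Hence $\eta\le k/2$ on $[0,\infty)$. ∎

**Lemma 6.2.** *There is a model $Y$ on which the strict transform $D_Y$ of a general $D\in\mathcal M$ satisfies*
$$D_Y|_F\equiv k(\xi_Y+\tau\mathsf f),\qquad \tau<\tfrac85 .$$

*Proof.* Let $D=\operatorname{div}\varphi$. On a model $Y$, the rational section $\varphi$ of $k\xi_Y+jL$ has divisor $D_Y+cE_Y$ for some integer $c$. So the formula holds with $\tau=(j-c)/k$.

Let $t$ be a local equation of $e$. For an invariant divisor $\Theta=\frac1{rk}\operatorname{div}I(\varphi)$ we have
$$\tau=\deg\Theta-\operatorname{mult}_p\Theta+\frac1{rk}\operatorname{ord}_eI(t^{-c}\varphi). \tag{6.1}$$
In particular $\tau\in\frac1k\mathbb Z_{\ge0}$. Choose $Y$ with $\tau$ minimal.

Suppose the strict transform of $\mathcal M$ has multiplicity $\mu$ along a section of $E_Y\to T$. The elementary transformation along this section is $z=tz'$, and it changes $c$ to $c+\mu-k$. So $\mu\le k$ by minimality. By Bertini's theorem, a general $D_Y$ then has multiplicity at most $k$ along every such section.

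Lemma 6.1 now applies to $t^{-c}\varphi$ with $\kappa=\mathbb C(e)$; its first hypothesis holds by Lemma 3.1(a). By (6.1) and Proposition 5.2,
$$\tau<\tfrac{11}{10}+\tfrac12=\tfrac85 .\qquad∎$$

### 6.2. Jumping lines

Fix this model. Call a line in $T$ *jumping* if the corresponding surface $F$ has a section of self-intersection at most $-2$.

**Lemma 6.3.** *There are fewer than $1400$ jumping lines.*

*Proof.* Let $D_1,D_2\in\mathcal M$ be general. Let $\Gamma\subset F$ be a section with $\Gamma^2=-m\le-2$. By adjunction $\xi_Y\cdot\Gamma=-m$, so
$$D_{i,Y}\cdot\Gamma=k(\tau-m).$$

The conormal bundle $\mathcal N^*$ of $\Gamma$ in $Y$ is an extension of $\mathcal O(m)$ by $\mathcal O$. Let $\mu=\operatorname{mult}_\Gamma D_{i,Y}$. The leading term of the equation of $D_{i,Y}$ along $\Gamma$ is a nonzero section of $S^\mu\mathcal N^*\otimes\mathcal O(k(\tau-m))$. Hence $\mu m\ge k(m-\tau)$, and
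$$\mu\ge k(1-\tau/2)>k/5 .$$

So every jumping line has coefficient greater than $\frac1{100}$ in $\Psi=\frac1{4k^2}\pi_*(D_1\cdot D_2)$. The lemma follows from $\deg(\Psi\smallsetminus\ell)<14$. ∎

**Lemma 6.4.** *If the line is not jumping, then $|\xi_Y+\mathsf f|$ is a base point free pencil on $F$.*

*Proof.* Put $R=\xi_Y|_F+\mathsf f=-K_F-\mathsf f$. Since $K_F^2=4$, we have
$$R^2=0,\qquad -K_F\cdot R=2,\qquad R\cdot\mathsf f=2 .$$
By Riemann–Roch, $R$ is effective. On a smooth rational surface, a nef class with $R^2=0$ and $-K_F\cdot R=2$ defines a $\mathbb P^1$-fibration. So it suffices to show that $R$ is nef.

The class $R$ is positive on vertical curves. An irreducible curve $\Gamma$ with $R\cdot\Gamma<0$ is a component of a member of $|R|$, so it is a section or a bisection.

A section has $R\cdot\Gamma=\Gamma^2+1\ge0$. For a bisection, $R\sim\Gamma+V$ with $V$ effective and vertical, and $V\ne0$ because $R^2=0$. Then
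$$2p_a(\Gamma)-2=(R-V)\cdot(-V-\mathsf f)=-R\cdot V-2+V^2<-2,$$
which is impossible. ∎

### 6.3. Proof of Theorem B(3)

Let $T^\circ\subset T$ be the set of non-jumping lines. Let $G$ be the union of $\Delta$ and all lines through $p$ that are not in $T^\circ$. Then
$$\deg G\le5+20+1400<N .$$

By Lemma 6.4 and Grauert's theorem, the direct image of $\mathcal O_Y(\xi_Y+E_Y)$ on $T^\circ$ is a vector bundle of rank two, compatible with base change. It is trivial, since $T^\circ$ is an open subset of $\mathbb A^1$. A basis gives two vector fields $\varphi_1,\varphi_2$ on $\pi^{-1}(\mathbb P^2\setminus G)$, tangent to the fibres of $\pi$ and without common zeros.

Consider their bracket $[\varphi_1,\varphi_2]$. In a fibre coordinate it is the Wronskian of two binary quadratics. Its discriminant is a nonzero constant times their resultant, so it vanishes nowhere on $\mathbb P^2\setminus G$.

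Multiply the bracket by a large power of the equation of $G$. We get a nonzero $\varphi\in H^0(X,\xi+j'L)$ whose discriminant vanishes only on $G$. The discriminant generates the invariants of binary quadratics. Hence every invariant divisor of $\varphi$ is supported on $G$, contradicting (T).

This proves Theorem B, and Theorem A for $n=3$. ∎

## 7. A Fano threefold over $\mathbb C(t)$

**Proposition 7.1.** *Let $V$ be a smooth prime Fano threefold of genus $7$ over a field $K$ of characteristic zero. If every curve on $V$ defined over $K$ has anticanonical degree at least $12$, then $V$ contains no cylinder over $K$.*

*Proof.* Put $H=-K_V$, so that $H^3=12$ and $h^0(H)=9$. Suppose there is a cylinder. Lemma 2.1 gives a divisorial valuation $v$, with $A=A_V(v)$, and divisors $D_1,D_2\in|mH|$ over $K$ without common components, such that $v(D_i)=m(A+1)$.

Let $\mathfrak a$ be the ideal of $D_1\cap D_2$. Put $c=2A/(A+1)<2$, and let $\mathcal J=\mathcal J(\mathfrak a^{c/m})$ be the multiplier ideal. It is defined over $K$, and
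$$v(\mathcal J)>c(A+1)-A=A. \tag{7.1}$$

Suppose $\mathcal J$ vanishes along a curve $\Gamma$, which we may take to be defined over $K$. Along $\Gamma$, the log canonical threshold of $\mathfrak a$ is less than $2/m$. In dimension two one has $e(\mathfrak a)\ge4/\operatorname{lct}(\mathfrak a)^2$ [dFEM]. So $\Gamma$ has multiplicity greater than $m^2$ in the cycle $D_1\cdot D_2$, which has degree $12m^2$. Then $\deg\Gamma<12$, contrary to the hypothesis.

Thus $\mathcal J$ has finite colength. Since $(2-c)H$ is ample, Nadel vanishing gives $H^1(V,\mathcal J(H))=0$. So the colength is at most $9$.

By (7.1), $\mathcal J$ is not log canonical at some geometric point. Degenerate it there to a monomial ideal. This preserves the colength, and the limit is still not log canonical. So there are weights $w_1,w_2,w_3\ge0$ such that every monomial in the limit has weight greater than $w_1+w_2+w_3$.

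Pair each exponent $a\in\{0,1,2\}^3$ with $(2,2,2)-a$. This shows that at least $14$ of these $27$ monomials have weight at most $w_1+w_2+w_3$. The colength is therefore at least $14$, a contradiction. ∎

Let $\Sigma\subset\mathbb P^{15}$ be the spinor tenfold, with hyperplane class $H$. It is arithmetically Cohen–Macaulay of degree $12$, with $K_\Sigma=-8H$. Its cohomology satisfies $H^2(\Sigma,\mathbb Z)=\mathbb ZH$ and $H^4(\Sigma,\mathbb Z)=\mathbb ZH^2$. Its smooth three-dimensional transverse linear sections are prime Fano threefolds of genus $7$.

Choose very general linear forms $z_0,\dots,z_{10}$. Define $\mathcal Y\subset\Sigma\times\mathbb P^1$ by
$$z_0=\dots=z_4=0,\qquad t_1z_5=t_0z_6,\qquad t_1z_7=t_0z_8 .$$
Let $V$ be the generic fibre of $\mathcal Y\to\mathbb P^1$, a variety over $K=\mathbb C(t_1/t_0)$.

**Lemma 7.2.** *Let $K'$ be the function field of a smooth $K$-variety with a $K$-point, for example $K'=K$. Then every curve on $V_{K'}$ has degree divisible by $12$.*

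*Proof.* Let $F$ be the fibre class on the smooth fourfold $\mathcal Y$. We have $K_{\mathcal Y}=-H$. We first show that $h^{1,3}(\mathcal Y)\ne0$.

For $1\le i\le7$, the bundles $\mathcal O_\Sigma(-i)$ and $T_\Sigma(-i)$ are acyclic by the Borel–Weil–Bott theorem. For the latter, the shifted weight $(5,4,2,1,0)-\frac i2(1,1,1,1,1)$ has two entries with sum zero. By Serre duality, $\Omega_\Sigma(-i)$ is also acyclic for $1\le i\le7$. The Koszul resolution therefore gives
$$\chi(\Omega_\Sigma|_{\mathcal Y})=-1,\qquad \chi(\mathcal O_{\mathcal Y}(aF))=a+1 .$$
By Serre duality on $\mathcal Y$, we have $\chi(-H)=1$ and $\chi(-H-F)=2$. The conormal sequence gives
$$\chi(\Omega_{\mathcal Y})=\chi(\Omega_\Sigma|_{\mathcal Y})+\chi(-2F)-5\chi(-H)-2\chi(-H-F)=-11 .$$
The Lefschetz theorem gives $b_1=b_3=0$ and $b_2=h^{1,1}=2$. Hence $h^{1,3}(\mathcal Y)=9$.

Dropping the last equation gives a smooth fivefold. By the Lefschetz theorem, its integral $H^4$ is $\mathbb ZH^2\oplus\mathbb ZHF$. The fourfold $\mathcal Y$ is a very general very ample divisor in this fivefold, and its vanishing cohomology is not purely of type $(2,2)$. By the Noether–Lefschetz monodromy argument [Vo, §§3.2–3.3], every rational Hodge class in $H^4(\mathcal Y)$ comes from the fivefold. The restriction map on integral $H^4$ has torsion-free cokernel, again by the Lefschetz theorem.

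So every surface in $\mathcal Y$ has class $aH^2+bHF$ with $a,b\in\mathbb Z$. Its generic fibre has degree $12a$. This proves the lemma for $K'=K$.

In general, a curve on $V_{K'}$ gives a $K'$-point of a Hilbert scheme of $V$, which is projective. By the Lang–Nishimura lemma, that Hilbert scheme has a $K$-point. So $V$ contains a one-dimensional subscheme of the same degree. ∎

*Proof of Theorem C.* The threefold $V$ has a $K$-point by [GHS]. A smooth prime Fano threefold of genus $7$ over a field of characteristic zero is rational if it has a rational point [KP, Theorem 1.1]. By Proposition 7.1 and Lemma 7.2, $V$ contains no cylinder over $K$. ∎

## 8. Dimensions $n\ge4$

Put $m=n-3$. Choose a smooth rational projective variety $S$ of dimension $m$ with finitely generated Cox ring $Q$, together with a morphism $(t_0:t_1)\colon S\to\mathbb P^1$ that has a section and whose general fibre is not uniruled. The following choices work.

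- For $m=1$, take $S=\mathbb P^1$.
- For $m=2$, take the rational elliptic surface of the Hesse pencil. It is extremal, so its Cox ring is finitely generated [AGL].
- For $m\ge3$, take the blowup of $\mathbb P^m$ along $\{g_0=g_1=0\}$, where $g_0,g_1$ are general forms of degree $m+1$. Here $Q=\mathbb C[y_0,\dots,y_m,e,t_0,t_1]/(et_0-g_0,\ et_1-g_1)$.

The forms $z_i$ of §7 define a finite flat map $\rho\colon\Sigma\to\mathbb P^{10}$. The homogeneous coordinate ring $R_\Sigma$ is free of rank $12$ over $\mathbb C[z]=\mathbb C[z_0,\dots,z_{10}]$.

Let $\psi=(\psi_0,\dots,\psi_{10})$ be forms of bidegree $(1,3)$ in $(x_0,\dots,x_3;\,t_0,t_1)$. Put
$$R_\psi=Q[x_0,\dots,x_3]\otimes_{\mathbb C[z]}R_\Sigma,\qquad z_i\mapsto\psi_i .$$
For every $\psi$, this ring is free of rank $12$ over $Q[x_0,\dots,x_3]$.

A general $\psi$ defines a morphism $\mathbb P^3\times S\to\mathbb P^{10}$. For such $\psi$, put
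$$\mathcal X_\psi=(\mathbb P^3\times S)\times_{\mathbb P^{10}}\Sigma .$$

**Lemma 8.1.** *For general $\psi$, the variety $\mathcal X_\psi$ is smooth, projective and rational of dimension $n$. If it contains a cylinder, then $R_\psi$ has a nonzero locally nilpotent derivation.*

*Proof.* Smoothness follows from Kleiman's transversality theorem.

Next we show that all fibres of $\mathcal X_\psi\to S$ are integral. Since $\rho$ is finite, the locus where $d\rho$ has rank $r$ has dimension at most $r$. For a point $x$ of this locus, the $3$-planes $\Pi\ni\rho(x)$ that are not transverse to $\rho$ at $x$ have codimension at least $7+\max(r-6,0)\ge r+1$ in the Grassmannian. Hence the $3$-planes $\Pi$ for which $\rho^{-1}(\Pi)$ has non-isolated singularities form a set of codimension at least two.

Non-injective linear maps $\mathbb C^4\to\mathbb C^{11}$ also have codimension at least two. For general $\psi$, the curve $t\mapsto\psi(\cdot,t)$ avoids both loci. Every fibre is then a connected Cohen–Macaulay threefold with isolated singularities, so it is integral.

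The generic fibre is obtained by base change from a smooth prime Fano threefold of genus $7$ over $\mathbb C(t)$. It is rational by [GHS] and [KP], so $\mathcal X_\psi$ is rational.

The Picard group of the generic fibre is $\mathbb ZH$. Since all fibres are integral, $\operatorname{Pic}\mathcal X_\psi=\operatorname{Pic}(\mathbb P^3\times S)$. By the projection formula, $R_\psi$ is the Cox ring of $\mathcal X_\psi$.

Let $U=Z\times\mathbb A^1$ be a cylinder. Shrink $Z$ so that $U$ is affine and all line bundles of $\mathcal X_\psi$ are trivial on $U$. The complement of $U$ is the zero set of a homogeneous element $s\in R_\psi$, and $R_\psi[1/s]$ is a Laurent polynomial ring over $\mathcal O(U)$.

Differentiation along $\mathbb A^1$ extends to a locally nilpotent derivation $\partial$ of this ring. It kills the unit $s$. So for large $a$, the derivation $s^a\partial$ is locally nilpotent and preserves the finitely generated ring $R_\psi$. ∎

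Now consider the degenerate tuple
$$\psi^*=t_0t_1\cdot(0,0,0,0,0,\ t_0x_0,\ t_1x_0,\ t_0x_1,\ t_1x_1,\ t_0x_2,\ t_0x_3).$$

**Lemma 8.2.** *The ring $R=R_{\psi^*}$ has no nonzero locally nilpotent derivation.*

*Proof.* Put $K'=\operatorname{Frac}Q$. Then $R'=R\otimes_QK'$ is the homogeneous coordinate ring of $V_{K'}$, with $V$ as in §7. Since $R$ is free over $Q$, it embeds in $R'$ and is a domain.

Suppose $\partial\neq0$ is a locally nilpotent derivation of $R$. Consider the corresponding $\mathbb G_a$-action on $\operatorname{Spec}R$.

*Step 1: $\partial t_0=\partial t_1=0$.* Over $\{t_0t_1=0\}$, the fibres of the finite map $\operatorname{Spec}R\to\operatorname{Spec}Q[x_0,\dots,x_3]$ are given by $R_\Sigma/(z_0,\dots,z_{10})$. This is an Artin local algebra of embedding dimension $5$. So the local ring of $R$ at a generic point of $\{t_0t_1=0\}$ is not a discrete valuation ring.

Every component of this divisor is therefore a component of the singular locus, and is preserved by the action. Hence $t_0$ and $t_1$ have no zeros on a general orbit, so they are constant on it.

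*Step 2: $\partial Q=0$.* Outside a closed set of codimension at least two, $\operatorname{Spec}Q$ is a torsor over $S$ under a torus. By flatness, the preimage of that closed set has codimension at least two in $\operatorname{Spec}R$. A general orbit avoids it, and so maps to $S$.

By Step 1, the image lies in a general fibre of $S\to\mathbb P^1$, and it passes through a general point of that fibre. The fibre is not uniruled, so the image is a point. The image of the orbit in $\operatorname{Spec}Q$ then lies in a torus, so it is also a point.

*Step 3: a cylinder in $V_{K'}$.* By Step 2, $\partial$ extends to a nonzero $K'$-linear locally nilpotent derivation of the graded ring $R'$. Replacing it by its top homogeneous component, we may assume that it is homogeneous.

We follow [KPZ1]. Choose a homogeneous $a$ with $\partial a\neq0$ and $\partial^2a=0$. Invert $\partial a$ and finitely many further homogeneous elements of $\ker\partial$. The resulting ring has the form
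$$R_0[c^{\pm1},\ a/\partial a],$$
where $R_0$ lies in degree zero and $c$ is homogeneous of positive degree. Its degree zero part is a polynomial ring in one variable over $R_0$. So $V_{K'}$ contains a cylinder.

The field $K'$ is purely transcendental over $\mathbb C(S)$, and $S\to\mathbb P^1$ has a section. So Lemma 7.2 applies to $K'$, and the cylinder contradicts Proposition 7.1. ∎

*Proof of Theorem A for $n\ge4$.* Let $k_0\subset\mathbb C$ be a countable algebraically closed field over which $\Sigma$, the $z_i$, $S$, $Q$ and the $t_i$ are defined. Choose $\psi$ with coefficients algebraically independent over $k_0$. Then Lemma 8.1 applies to $\psi$.

Suppose $\mathcal X_\psi$ contains a cylinder. Then $R_\psi$ has a nonzero locally nilpotent derivation $\partial$.

The specialization $\psi\mapsto\psi^*$ extends to a valuation ring $\mathcal O\supset k_0$ with fraction field $\mathbb C$ and residue field $k_0$. The construction of $R_\psi$, carried out over $\mathcal O$, gives a finitely generated $\mathcal O$-algebra $\mathcal R$ that is free as an $\mathcal O$-module. Its generic fibre is $R_\psi$, and its closed fibre becomes $R_{\psi^*}$ after extending scalars to $\mathbb C$.

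Expand the values of $\partial$ on finitely many generators of $\mathcal R$ in an $\mathcal O$-basis of $\mathcal R$. Divide $\partial$ by a coefficient of least valuation. The resulting derivation preserves $\mathcal R$ and is nonzero modulo the maximal ideal of $\mathcal O$. Its reduction gives a nonzero locally nilpotent derivation of $R_{\psi^*}$, contradicting Lemma 8.2.

So $\mathcal X_\psi$ is a smooth rational projective variety of dimension $n$ that contains no cylinder. ∎
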